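\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\qa}{\acute q}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}

\title{Existence, uniqueness and stability for fixed angle inverse scattering\\ by space and time dependent potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that recovering a space and time dependent potential in the wave equation, from plane waves arriving from a single direction, is a well-posed problem in every space dimension $n\ge2$. The map from the potential to the data is a biholomorphism from a Banach space $X$ onto an open subset of $X$. So the data satisfy no compatibility conditions. The potentials may be large, unbounded and of unbounded support; for $n=3$ the space $X$ is a scale invariant Besov subspace of $L^2(\R^4)$. We give a convergent layer stripping procedure which stops after finitely many layers exactly when the data come from a potential in $X$, and we show that this can fail.
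\end{abstract}

\section{Introduction}

Suppose $n\ge2$ and, for now, that $q(x,t)$ is a complex valued function in $C_c^\infty(\R^n\times\R)$. We write $x=(y,z)$ with $y\in\R^{n-1}$ and use the coordinates $(s,r,y)$, where
\[
s=t-z,\qquad r=(t+z)/4,\qquad \Box=\pa_t^2-\Delta_x=\pa_s\pa_r-\Delta_y .
\]
For a delay $\tau\in\R$, let $V_\tau$ be the solution of
\begin{equation}\label{eq:V}
(\Box+q)V_\tau=0\quad\text{on }\R^{n+1},\qquad V_\tau=\delta(s-\tau)\quad\text{for }t\ll0 .
\end{equation}
If $q=0$ for $t\ge T$, our data are the Cauchy data on $t=T$ of all the $V_\tau$. By Duhamel's formula, they carry the same information as the restrictions of the Fourier transforms $\widehat{qV_\tau}$ to the light cone.

It is convenient to assemble the data into one function on space-time. Let $U_\lambda=\int e^{i\lambda\tau}V_\tau\,d\tau$ be the response to the incoming wave $e^{i\lambda s}$. With $(\sigma,m,\xi)$ dual to $(s,r,y)$, the scattering amplitude is
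\[
A(\zeta,\lambda)=\widehat{qU_\lambda}(\zeta),\qquad \zeta=(|\xi|^2/m,\,m,\,\xi),\quad m\neq0,\quad \lambda\in\R .
\]
To first order in $q$ it equals $\widehat q(\zeta-(\lambda,0,0))$, and every frequency with $m\ne0$ has the form $\zeta-(\lambda,0,0)$ in exactly one way. So the data are equivalent to the Born approximation $\F(q)$, defined by
\begin{equation}\label{eq:Fdef}
\widehat{\F(q)}\big(\zeta-(\lambda,0,0)\big)=A(\zeta,\lambda).
\end{equation}
Both $q$ and $\F(q)$ depend on $n+1$ variables, so the problem is formally determined. This count suggests more than injectivity. It suggests that the data can be prescribed freely, so that $\F$ is a change of variables on a space of potentials. Our goal is to prove this. We first describe what is known.

With all incoming directions, or with the full boundary response, the problem is overdetermined. Uniqueness for time dependent potentials is proved in \cite{St,RSj}, and for unbounded ones in \cite{HK}. Overdetermined data must obey compatibility conditions, and even for time independent potentials these are intricate; see \cite{Fa,HN}.

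For formally determined problems with time independent potentials, Eskin and Ralston \cite{ER} showed that the backscattering map is a local diffeomorphism at generic potentials; see also \cite{MU}. These results do not give global injectivity. Rakesh and Salo \cite{RS}, adapting the method of Bukhgeim and Klibanov \cite{BK}, proved uniqueness and stability for two plane waves from opposite directions.

The work closest to ours is that of Krishnan, Rakesh and Senapati \cite{KRS}. For the data above, they proved Lipschitz stability among smooth time dependent potentials with a fixed compact support and a given bound in $C^{7+[n/2]}$. With more directions they also recovered first order coefficients. Their idea is that the potential on a wave front is controlled by the data and by the potential at later times. It has since been used for Lorentzian metrics by Oksanen, Rakesh and Salo \cite{ORS}, and for potentials on Lorentzian manifolds by Filippas and Oksanen \cite{FO}. Backscattering by small time dependent potentials is treated in \cite{NOS}. These articles compare two smooth media whose data are given. They do not address whether a given function is the data of any medium.

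Global results which include existence are classical in one space dimension; see \cite{Ni} for time dependent potentials. They are also known for the integrable two dimensional $\bar\pa$ scattering transform \cite{NRT}. We know of no such result for the wave equation with $n\ge2$.

Our results have two limitations. We treat only the zeroth order coefficient. Also, our potentials decay in time in an averaged sense, so the fixed angle problem for time independent potentials is not covered.

We now define the spaces. Let $\cH=L^2(\R^n_{r,y})$, with norm $\|\cdot\|$. We regard a function on space-time as a function $q(s)$ with values in $\cH$. The Fourier multipliers
\[
E(s)=e^{is|\xi|^2/m}
\]
form a unitary group on $\cH$ which commutes with complex conjugation. We write $Ef$ for the free wave $s\mapsto E(s)f$, and $\pa_r^{-1}$ for the multiplier $1/(im)$. If $n\ge4$ we split $\xi=(\xi',\xi'')\in\R^2\times\R^{n-3}$. For $\alpha=(j,\nu)\in\Z\times\Z^{n-3}$, let $P_\alpha$ be the Fourier projection to the set
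\[
2^j\le|m|<2^{j+1},\qquad \xi''\in\nu+[0,1)^{n-3},
\]
and let $\cH_\alpha=P_\alpha\cH$. When $n=2,3$, the index $\nu$ and the condition on $\xi''$ are absent. Put
\[
p=2,\quad \rho_\alpha=1\quad\text{if }n\ge3;\qquad\quad p=4/3,\quad \rho_\alpha=\max(1,2^{-j/4})\quad\text{if }n=2 .
\]
The Banach spaces $Y\subset\cH$ and $X\subset L^p(\R;Y)$ are defined by the norms
\[
\|f\|_Y=\sum_\alpha\rho_\alpha\|P_\alpha f\|,\qquad \|q\|_X=\sum_\alpha\rho_\alpha\|P_\alpha q\|_{L^p(\R;\cH)} .
\]
The Schwartz class embeds continuously and densely in $X$, so $C_c^\infty$ is dense in $X$.

For $n=3$ the norm is just $\sum_j\|P_jq\|_{L^2(\R^4)}$. Up to a factor $2$ it is invariant under the scaling $q\mapsto\lambda^2q(\lambda\,\cdot)$ of the equation. It is finite, for example, for compactly supported $q\in H^\ep(\R^4)$ with any $\ep>0$.

For an interval $I$ in the variable $s$, we put $\|q\|_{X(I)}=\|1_Iq\|_X$. This is continuous in the endpoints of $I$. For disjoint intervals, Minkowski's inequality and $p\le2$ give
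\begin{equation}\label{eq:div}
\sum_i\|q\|_{X(I_i)}^2\le\|q\|_X^2 .
\end{equation}
So $\R$ can be cut into at most $1+\|q\|_X^2/\ep^2$ intervals with $\|q\|_{X(I_i)}\le\ep$.

For a family $B=(B(\tau))$ of bounded operators on $Y$, with any parameter set, we define
\[
\tn{B}=\sup_\beta\sum_\alpha\frac{\rho_\alpha}{\rho_\beta}\,\sup_\tau\|P_\alpha B(\tau)P_\beta\|_{\cH\to\cH}.
\]
This norm is complete and submultiplicative, and it dominates the operator norm on $Y$. If $B(\tau)$ is continuous in $\tau\in I$, we set
\[
(B\star q)(\tau)=E(\tau)B(\tau)E(-\tau)q(\tau).
\]
Then $(BB')\star q=B\star(B'\star q)$, and the triangle inequality gives
\begin{equation}\label{eq:star}
\|B\star q\|_{X(I)}\le\tn{B}\,\|q\|_{X(I)} .
\end{equation}
Throughout, $C$ and $c$ denote positive constants which depend only on $n$.

We begin with the forward problem. With $\phi=\pa_rv$, the equation $(\Box+q)v=0$ becomes the evolution equation $\pa_s\phi=(\Delta_y-q)\pa_r^{-1}\phi$, which can be solved in both directions.

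\begin{prop}[The propagator]\label{prop:G}
To each $q\in X$ one can associate bounded operators $G_q(b,a)$ on $Y$, continuous in $a,b\in[-\infty,\infty]$, with the following properties.
\begin{enumerate}
\item[(a)] $G_q(a',b)G_q(b,a)=G_q(a',a)$, and $G_q(a,a)=G_0(b,a)=\Id$. The operator $G_q(b,a)$ depends only on the values of $q(s)$ for $s$ between $a$ and $b$.
\item[(b)] If $f\in Y$ and $\phi(s)=E(s)G_q(s,a)f$, there is a function $v$ with
\[
\pa_rv=\phi,\qquad (\Box+q)v=0 .
\]
The functions $|v|^2$ and $qv$ are uniformly locally integrable, and $v(s,r+R,y)\to0$ in $L^2_{loc}$ as $|R|\to\infty$.
\item[(c)] If $a$ is finite and $\phi(a)$ vanishes for $r>0$, then so does $\phi(s)$ for all $s\le a$.
\item[(d)] The map $q\mapsto G_q$ is holomorphic on $X$ for the norm $\tn{\cdot}$, with parameter $(a,b)$, and $\tn{G_q}\le\exp\big(C(1+\|q\|_X^2)\big)$.
\end{enumerate}
\end{prop}

\begin{prop}[The delta function solution]\label{prop:V}
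Suppose $q\in C_c^\infty(\R^{n+1})$, and let $v_\tau$ be the solution in Proposition \ref{prop:G}(b) with $\phi(\tau)=-q(\tau)$. Then $V_\tau=\delta(s-\tau)+1_{s>\tau}v_\tau$, and
\begin{equation}\label{eq:F}
\F(q)=G_q(\infty,\cdot)\star q .
\end{equation}
\end{prop}

By \eqref{eq:star} and Proposition \ref{prop:G}(d), formula \eqref{eq:F} gives the unique continuous extension of $\F$ to a map $X\to X$. This extension is holomorphic, $\F(0)=0$, and $\F'(0)=\Id$. By Proposition \ref{prop:G}(a),
\begin{equation}\label{eq:inv}
q=G_q(\cdot,\infty)\star\F(q),\qquad \F(1_{s>a}q)=1_{s>a}\F(q).
\end{equation}

We now state our results. The first is uniqueness and stability on all of $X$.

\begin{theorem}[Stability]\label{thm:stab}
If $\|q\|_X,\|\qa\|_X\le M$, then
\[
\|q-\qa\|_X\le e^{C(1+M^2)}\,\|\F(q)-\F(\qa)\|_X .
\]
\end{theorem}

The a priori bound, the error and the data are all measured in the same norm. This is what makes the next theorem, our main result, possible.

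\begin{theorem}[Well-posedness]\label{thm:exist}
The set $\F(X)$ is open in $X$, and $\F:X\to\F(X)$ is a bijection with a holomorphic inverse. For each $q\in X$, the set $\F(X)$ contains the ball with center $\F(q)$ and radius $\exp\big(-C(1+\|q\|_X^2)\big)$. The potential $q$ is real if and only if $\F(q)$ is real.
\end{theorem}

So if the data of any potential are corrupted by an arbitrary small error in $X$, the result is the exact data of one and only one potential, and that potential is close to the original. Also, the whole scattering operator $G_q(\infty,-\infty)$ is a holomorphic function of the data from one direction, and these data are free parameters.

Next we construct the potential from the data, and give a criterion for belonging to $\F(X)$.

\begin{theorem}[Reconstruction and the range]\label{thm:rec}
For every $d\in X$ there are a unique $s_*\in[-\infty,\infty)$ and a unique function $q$ on $\{s>s_*\}$ such that
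\[
1_{s>a}q\in X,\qquad \F(1_{s>a}q)=1_{s>a}d\qquad\text{for all }a>s_*,
\]
and one of the following holds:
\begin{enumerate}
\item[(i)] $s_*=-\infty$, $q\in X$ and $\F(q)=d$;
\item[(ii)] $\|q\|_{X(a,\infty)}\to\infty$ as $a\downarrow s_*$, and $d\notin\F(X)$.
\end{enumerate}
The function $q$ is obtained on successive layers $a<s<b$, on each one by iterating an explicit contraction with Lipschitz constant $1/2$. In case (i) the procedure stops after at most $1+C\|q\|_X^2$ layers. In case (ii) it does not stop.
\end{theorem}

The idea of closing the wave equation by the relation between $q$ and the wave on its front appears, for time independent potentials, in the schemes of Morawetz \cite{Mo} and of Yagle and Levy \cite{YL}. Our last result shows that case (ii) occurs, and that for $n=3$ the space $X$ cannot be replaced by $L^2$.

\begin{theorem}[Sharpness]\label{thm:sharp}
\leavevmode
\begin{enumerate}
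\item[(a)] There is a real $d\in X$ which is not in $\F(X)$.
\item[(b)] If $n=3$, the map $\F$ is not continuous for the $L^2(\R^4)$ norm, even on bounded subsets of $X$.
\end{enumerate}
\end{theorem}

The proofs use no Carleman estimate. They rest on two points. The first is that \eqref{eq:inv} is a nonlinear Volterra equation for $q$ which makes sense for arbitrary data. The second is that this equation loses no derivatives in $X$. For $n=3$ this is an endpoint statement, as Theorem \ref{thm:sharp}(b) shows. It comes from the bilinear estimate in Section \ref{sec:bil}. Sections \ref{sec:bil} and \ref{sec:fwd}, which prove the two propositions, do not use the theorems.

We fix one more constant. By Proposition \ref{prop:G}(d) and Cauchy's estimate, there is an $L=L(n)\ge1$ such that
\begin{equation}\label{eq:L}
\tn{G_q}\le L,\qquad \tn{G_q-G_{\qa}}\le L\|q-\qa\|_X\qquad\text{if }\|q\|_X,\|\qa\|_X\le1 .
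\end{equation}
When $a,b$ are restricted to an interval $I$, Proposition \ref{prop:G}(a) lets us replace $X$ by $X(I)$ in \eqref{eq:L}.

\section{Proof of Theorem \ref{thm:stab}}

Let $d=\F(q)$ and $\acute d=\F(\qa)$, and define
\[
B(\tau)=G_q(\tau,\infty)G_{\qa}(\infty,\tau)-\Id .
\]
By \eqref{eq:F} we have $G_q(\cdot,\infty)\star\acute d=\qa+B\star\qa$. Subtracting this from the first identity in \eqref{eq:inv} gives
\begin{equation}\label{eq:diff}
q-\qa=G_q(\cdot,\infty)\star(d-\acute d)+B\star\qa .
\end{equation}

Put $\ep=1/(2L^2)$. Using \eqref{eq:div}, choose $\infty=s_0>s_1>\dots>s_N=-\infty$, with $N\le1+2M^2/\ep^2$, so that $q$ and $\qa$ have norm at most $\ep$ on each $I_i=[s_i,s_{i-1}]$. Define the finite numbers
\[
Q_i=\|q-\qa\|_{X(I_i)},\qquad B_i=\tn{B|_{I_i}},\qquad D=\tn{G_q}\,\|d-\acute d\|_X .
\]
Since $B(\infty)=0$, we put $B_0=0$. From \eqref{eq:diff} and \eqref{eq:star},
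\begin{equation}\label{eq:Qi}
Q_i\le D+\ep B_i .
\end{equation}

For $\tau\in I_i$ and $b=s_{i-1}$, Proposition \ref{prop:G}(a) gives
\[
B(\tau)=G_q(\tau,b)B(b)G_{\qa}(b,\tau)+\big(G_q(\tau,b)-G_{\qa}(\tau,b)\big)G_{\qa}(b,\tau).
\]
Hence, by \eqref{eq:L} and \eqref{eq:Qi},
\[
B_i\le L^2B_{i-1}+L^2Q_i\le L^2(B_{i-1}+D)+\tfrac12B_i .
\]
So $B_i\le2L^2(B_{i-1}+D)$, and by induction $B_i\le(4L^2)^iD$. Therefore
\[
\|q-\qa\|_X\le\sum_{i=1}^NQ_i\le2N(4L^2)^ND .
\]
The theorem follows from the bound on $N$ and Proposition \ref{prop:G}(d). \qed

\section{Proof of Theorem \ref{thm:exist}}

The map $\F$ is injective by Theorem \ref{thm:stab}. Fix $q\in X$ and let $K=\exp\big(C(1+\|q\|_X^2)\big)$, with $C$ large. Applying Theorem \ref{thm:stab} to difference quotients gives
\[
\|h\|_X\le K\|\F'(\theta q)h\|_X,\qquad h\in X,\quad 0\le\theta\le1 .
\]
The operators $\F'(\theta q)$ depend continuously on $\theta$, and $\F'(0)=\Id$. By the method of continuity, $\F'(q)$ is invertible, and its inverse has norm at most $K$. So $\F$ is locally biholomorphic at every point. This proves the first assertion.

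By \eqref{eq:F}, Proposition \ref{prop:G}(d) and Cauchy's estimate, $\|\F''\|\le K$ on the unit ball centered at $q$. So if $\|d-\F(q)\|_X\le1/(4K^3)$, the map
\[
h\mapsto h-\F'(q)^{-1}\big(\F(q+h)-d\big)
\]
is a contraction of the ball $\|h\|_X\le1/(2K^2)$ into itself. Its fixed point satisfies $\F(q+h)=d$.

Finally, for $q\in C_c^\infty$ the amplitude of $\overline q$ is $\overline{A(-\zeta,-\lambda)}$, so $\F(\overline q)=\overline{\F(q)}$. Conjugation is an isometry of $X$, so this identity holds on $X$ by density. As $\F$ is injective, $q$ is real exactly when $\F(q)$ is. \qed

\section{Proof of Theorem \ref{thm:rec}}

Let $\ep=1/(2L)$. Suppose $q$ has been found on $s>b$, with $1_{s>b}q\in X$ and $\F(1_{s>b}q)=1_{s>b}d$. At the start $b=\infty$. The operator $G_q(b,\infty)$ is then known, and so is
\[
e=G_q(b,\infty)\star d\in X .
\]
If $\|e\|_{X(-\infty,b)}\le\ep$, take $a=-\infty$; this is the last layer. Otherwise choose $a\in(-\infty,b)$ with $\|e\|_{X(a,b)}=\ep$. Let $I=(a,b)$.

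By \eqref{eq:F} and Proposition \ref{prop:G}(a), the extension of $q$ by a function $h$ supported in $I$ has data $d$ on $I$ if and only if
\begin{equation}\label{eq:fix}
h=G_h(\cdot,b)\star(1_Ie).
\end{equation}
By \eqref{eq:star} and \eqref{eq:L}, the right side maps the set $\{h=1_Ih,\ \|h\|_X\le1\}$ into itself, with Lipschitz constant $L\ep=1/2$. Its fixed point extends $q$ to $s>a$.

From \eqref{eq:fix} we have $1_Ie=G_h(b,\cdot)\star h$. So $\|q\|_{X(I)}\ge\ep/L$ unless $I$ is the last layer. After $N$ such layers, \eqref{eq:div} gives
\begin{equation}\label{eq:count}
\|q\|_{X(a,\infty)}^2\ge N\ep^2/L^2 .
\end{equation}
If the procedure stops, then (i) holds, and \eqref{eq:count} bounds the number of layers.

If it does not stop, let $s_*$ be the limit of the endpoints $a$. The norms tend to infinity by \eqref{eq:count}. If $d$ were equal to $\F(\qa)$ with $\qa\in X$, then \eqref{eq:inv} and the injectivity of $\F$ would give $1_{s>a}q=1_{s>a}\qa$ for all $a>s_*$, and the norms would be bounded. So (ii) holds.

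In the same way, any two pairs $(s_*,q)$ as in the theorem agree where both are defined. The alternatives (i) and (ii) then force them to have the same $s_*$. \qed

\section{Proof of Theorem \ref{thm:sharp}}

\noindent\underline{Data which come from no potential.}

We choose data for which the inverse problem reduces to one semilinear wave equation. Fix a nonzero $g\ge0$ in $C_c^\infty(\R^n)$, supported in $r<0$. For $\Lambda>0$ let
\[
d(s)=\Lambda\,1_{[0,1]}(s)\,E(s-1)\pa_rg .
\]
This is a real element of $X$. Suppose $d=\F(q)$. Then $q$ is real. By \eqref{eq:inv}, $q$ vanishes for $s\notin[0,1]$, and on $[0,1]$ it equals
\[
\phi(s)=\Lambda E(s)G_q(s,1)E(-1)\pa_rg .
\]
Let $v$ be given by Proposition \ref{prop:G}(b). On the strip $0<s<1$, the function $\pa_rv=\phi$ is real, and it vanishes for $r>0$ by Proposition \ref{prop:G}(c). Since the translates of $v$ tend to zero, $v$ too is real and vanishes for $r>0$. On this strip the equation $(\Box+q)v=0$ reads
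\begin{equation}\label{eq:nl}
\pa_s\phi=\Delta_yv-\tfrac12\pa_r(v^2).
\end{equation}

Let $\theta(r,y)\ge0$ be a Schwartz function equal to $\exp(r-\sqrt{1+|y|^2})$ for $r\le1$. On the support of $v$ we have $\pa_r\theta=\theta$ and $|\Delta_y\theta|\le C\theta$. Define
\[
J(s)=-\int\phi(s)\,\theta\,dr\,dy,\qquad W(s)=\int v(s)^2\,\theta\,dr\,dy .
\]
Then $J$ is continuous on $[0,1]$, and $J(1)=\Lambda\int g\theta$. Also $W\in L^1(0,1)$, since $v^2$ is uniformly locally integrable. For almost every $s$ we have $J=\int v\theta$, so $J^2\le CW$. Testing \eqref{eq:nl} against $\theta$ shows that $J$ is absolutely continuous, with
\[
-J'=\tfrac12W+\int v\,\Delta_y\theta\ \ge\ \tfrac12W-C\sqrt W\ \ge\ 2cJ^2-C .
\]
If $\Lambda$ is large, it follows that $J\ge J(1)>0$ and $-J'\ge cJ^2$ on $[0,1]$. Then $(1/J)'\ge c$, so $1/J(1)>c$. This is false for large $\Lambda$, which proves (a).

\medskip
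\noindent\underline{Failure of continuity in $L^2$.}

Let $n=3$. Choose $f\in\cH_0$, with $\widehat f\in C_c^\infty$, so that $v=\pa_r^{-1}Ef$ satisfies $v(5/2,0,0)\ne0$. Then choose $q_0\in C_c^\infty(\{2<s<3\})$ so that
\[
f_*=\int E(-s)q_0(s)\,v(s,0,0)\,ds\ne0 .
\]
Define
\[
f_N=\frac1N\sum_{i=1}^N4^{-i}f(4^{-i}r,2^{-i}y),\qquad h_N=1_{[0,1]}Ef_N .
\]
The $i$-th term of the sum lies in $\cH_{-2i}$ and has norm $\|f\|$. So $\|h_N\|_X=\|f\|$, while $\|h_N\|_{L^2}=N^{-1/2}\|f\|\to0$. On the other hand, locally uniformly,
\[
v_N:=\pa_r^{-1}Ef_N=\frac1N\sum_{i=1}^Nv(s,4^{-i}r,2^{-i}y)\longrightarrow v(s,0,0).
\]

The quadratic term of $\F$ is $\F_2(q)=\frac1{2\pi}\int_0^{2\pi}e^{-2i\theta}\F(e^{i\theta}q)\,d\theta$. If $\F$ were $L^2$ continuous on bounded subsets of $X$, dominated convergence would give $\F_2(q_0+h_N)-\F_2(q_0-h_N)\to0$ in $L^2$. But by \eqref{eq:F}, and by \eqref{eq:Tsmooth} and \eqref{eq:neu} below, for $0<\tau<1$ this difference equals
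\[
-2E(\tau)\int E(-s)\,q_0(s)v_N(s)\,ds .
\]
Its norm in $\cH$ does not depend on $\tau$ and tends to $2\|f_*\|\neq0$. This proves (b). \qed

\section{The bilinear estimate}\label{sec:bil}

In this section $\alpha=(j,\nu)$ and $\beta=(k,\mu)$. Let $\cV_\beta$ be the Banach space of continuous maps $u:[-\infty,\infty]\to\cH_\beta$ for which
\[
\|u\|_{\cV_\beta}=\sup_s\|u(s)\|+\sup_{s_0<\dots<s_N}\Big(\sum_i\|u(s_i)-u(s_{i-1})\|^{4/3}\Big)^{3/4}
\]
is finite. We write $v[u](s)=\pa_r^{-1}E(s)u(s)$. For $q\in X$ and $a\in[-\infty,\infty]$, we define $T^a_{\alpha\beta}u$, with values in $\cH_\alpha$, by
\begin{equation}\label{eq:Tdef}
\big\langle(T^a_{\alpha\beta}u)(b),g\big\rangle=\int_a^b\!\int_{\R^n}q\,v[u]\,\overline{Eg}\;dr\,dy\,ds,\qquad g\in\cH_\alpha .
\end{equation}
Let $p'$ be the exponent conjugate to $p$.

\begin{prop}\label{prop:bil}
The operator $T^a_{\alpha\beta}$ maps $\cV_\beta$ to $\cV_\alpha$. Its norm is bounded by a number $K_{\alpha\beta}$, independent of $a$, and
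\begin{equation}\label{eq:K}
\sup_\beta\sum_\alpha\frac{\rho_\alpha}{\rho_\beta}K_{\alpha\beta}\le C_0\|q\|_X ,
\end{equation}
where $C_0$ depends only on $n$. Further, for every unit cube $Q\subset\R^{n+1}$,
\begin{equation}\label{eq:loc}
\|1_Qv[u]\|_{L^{p'}(\R;\cH)}\le C\rho_\beta\|u\|_{\cV_\beta}.
\end{equation}
\end{prop}

The proof needs three lemmas. The first collects estimates for free waves; the argument for \eqref{eq:free} is the standard one of \cite{KM}.

\begin{lemma}\label{lem:free}
Let $f\in\cH_\beta$ and $g\in\cH_\alpha$. If $n\ge3$, then
\begin{align}
\|P_\beta E(s)\|_{L^1\to L^\infty}&\le C2^{2k}|s|^{-1},\label{eq:disp}\\
\|Ef\cdot Eg\|_{L^2(\R^{n+1})}&\le C2^{\min(j,k)}\|f\|\,\|g\|.\label{eq:free}
\end{align}
In particular $\|Ef\|_{L^4(\R^{n+1})}\le C2^{k/2}\|f\|$. If $n=2$, then $\|Ef\|_{L^4(\R;L^\infty)}\le C2^{3k/4}\|f\|$.
\end{lemma}

\begin{proof}
For $n=3$ we read $\xi'=\xi$. When $n\ge3$, the Gaussian integral over $\xi'\in\R^2$ in the kernel of $P_\beta E(s)$ has modulus $\pi|m|/|s|$. Integrating in $m$ and $\xi''$ gives \eqref{eq:disp}. When $n=2$, the same calculation gives the bound $C2^{3k/2}|s|^{-1/2}$. The last assertion then follows from the $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality.

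For \eqref{eq:free} we may assume $k\le j$. We split $f$ and $g$ according to the sign of $m$. Conjugating a factor does not change the left side, so we may assume $m>0$ on both Fourier supports. Up to a constant, the space-time Fourier transform of the product at $(\sigma,m,\xi)$ is
\[
\int\widehat f(m_1,\xi_1)\,\widehat g(m_2,\xi_2)\,\delta\Big(\sigma-\frac{|\xi_1|^2}{m_1}-\frac{|\xi_2|^2}{m_2}\Big)\,dm_1\,d\xi_1 ,
\]
where $m_2=m-m_1$ and $\xi_2=\xi-\xi_1$. By the Cauchy--Schwarz inequality and Plancherel's theorem, it is enough to show that this delta measure has mass at most $C2^{2k}$ on the support of the integrand. As a function of $\xi_1'\in\R^2$, the argument of $\delta$ is a constant minus $(m_1^{-1}+m_2^{-1})\,|\xi_1'-m_1\xi'/m|^2$. So the integral in $\xi_1'$ is at most $\pi m_1$. Integrating over $2^k\le m_1<2^{k+1}$ and over a unit cube of $\xi_1''$ gives the bound.
\end{proof}

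A \emph{broken wave} in $\cH_\alpha$ is a function
\[
\psi=\sum_i1_{I_i}Eg_i,\qquad g_i\in\cH_\alpha,\qquad\sum_i\|g_i\|^4\le1,
\]
where the $I_i$ are finitely many disjoint intervals. The main step is that \eqref{eq:free} survives, with no loss in $j-k$, when the high frequency factor is broken. Candy and Herr \cite{CH} obtain estimates of this kind from bilinear restriction theory. In our setting there is a short direct proof.

\begin{lemma}\label{lem:broken}
Suppose $n\ge3$, $k\le j$, $f\in\cH_\beta$, and $\psi$ is a broken wave in $\cH_\alpha$. Then
\[
\|Ef\cdot\psi\|_{L^2(\R^{n+1})}\le C2^k\|f\| .
\]
\end{lemma}

\begin{proof}
Let $\|f\|=1$, discard the vanishing $g_i$, and put
\[
\tilde g_i=g_i/\|g_i\|,\qquad b_i=2^{-k}\|Ef\cdot E\tilde g_i\|_{L^2(I_i\times\R^n)} .
\]
Then $\|Ef\cdot\psi\|_{L^2}^2=2^{2k}\sum b_i^2\|g_i\|^2\le2^{2k}(\sum b_i^4)^{1/2}$. We claim that, for any set $S$ of $N$ indices,
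\begin{equation}\label{eq:NlogN}
\Big(\sum_{i\in S}b_i\Big)^2\le CN(1+\log N).
\end{equation}
Given this, the $N$-th largest of the $b_i^4$ is at most $C(1+\log N)^2/N^2$. So $\sum b_i^4\le C$, and the lemma follows.

To prove the claim, choose bounded functions $h_i$, compactly supported in $I_i\times\R^n$, with
\[
\|h_i\|_{L^2}\le1,\qquad \int Ef\cdot E\tilde g_i\cdot h_i\ge2^{k-1}b_i .
\]
Define
\[
F_i=\overline{h_i\,E\tilde g_i},\qquad e_i=\int P_\beta E(-s)F_i(s)\,ds,\qquad \eta_i(s)=\|h_i(s)\| .
\]
For every $f'\in\cH_\beta$ we have $\langle f',e_i\rangle=\int Ef'\cdot E\tilde g_i\cdot h_i$. Hence $\|e_i\|\le C2^k$ by \eqref{eq:free}, and
\[
2^{k-1}\sum_{i\in S}b_i\le\Big\|\sum_{i\in S}e_i\Big\| .
\]
Since $\|F_i(s)\|_{L^1}\le\eta_i(s)$, estimate \eqref{eq:disp} gives, for $i\ne l$,
\[
|\langle e_i,e_l\rangle|\le C2^{2k}D_{il},\qquad D_{il}=\iint\frac{\eta_i(s)\eta_l(s')}{|s-s'|}\,ds\,ds' .
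\]
The $\eta_i$ have disjoint supports and $L^2$ norms at most $1$. So if all the intervals indexed by $S_1$ lie to the left of all those indexed by $S_2$, Hilbert's inequality gives
\[
\sum_{i\in S_1,\ l\in S_2}D_{il}\le\pi|S_1|^{1/2}|S_2|^{1/2}\le\frac\pi2\big(|S_1|+|S_2|\big).
\]
Order the intervals of $S$ from left to right and bisect the list repeatedly, as in the Rademacher--Menshov argument. Each pair of indices is separated exactly once. There are at most $\lceil\log_2N\rceil$ generations, and each contributes at most $\pi N/2$. Hence $\|\sum_Se_i\|^2\le C2^{2k}N(1+\log N)$, which proves \eqref{eq:NlogN}.
\end{proof}

\begin{lemma}\label{lem:trans}
If $u\in\cV_\beta$ and $\psi$ is a broken wave in $\cH_\alpha$, then
\[
\|v[u]\,\psi\|_{L^{p'}(\R;\cH)}\le C\kappa_{jk}\|u\|_{\cV_\beta},\qquad
\kappa_{jk}=\begin{cases}\min(1,2^{(j-k)/2}),&n\ge3,\\ 2^{-k+\frac34\min(j,k)},&n=2.\end{cases}
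\]
If $n=2$, then also $\|v[u]\|_{L^4(\R;L^\infty)}\le C2^{-k/4}\|u\|_{\cV_\beta}$.
\end{lemma}

\begin{proof}
First let $u$ be a step function, taking the values $f_l$ on finitely many disjoint intervals. We prove the estimates with $\|u\|_{\cV_\beta}$ replaced by $\ell=(\sum\|f_l\|^2)^{1/2}$. Note that $\pa_r^{-1}$ has norm at most $2^{-k}$ on $\cH_\beta$.

If $n\ge3$ and $k\le j$, apply Lemma \ref{lem:broken} to each $\pa_r^{-1}f_l$ and add the squares. If $n\ge3$ and $k>j$, Lemma \ref{lem:free} gives $\|v[u]\|_{L^4}\le C2^{-k/2}\ell$ and $\|\psi\|_{L^4}\le C2^{j/2}$, and we use H\"older's inequality. If $n=2$, we use H\"older's inequality with the first or the second of the following pairs of bounds, according as $k\le j$ or $k>j$:
\begin{align*}
\|v[u]\|_{L^4(\R;L^\infty)}&\le C2^{-k/4}\ell, & \|\psi\|_{L^\infty(\R;\cH)}&\le1;\\
\|v[u]\|_{L^\infty(\R;\cH)}&\le2^{-k}\ell, & \|\psi\|_{L^4(\R;L^\infty)}&\le C2^{3j/4}.
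\end{align*}

For general $u$ we use the decomposition of Koch and Tataru \cite{KT}. Let $\|u\|_{\cV_\beta}=1$ and $N\ge0$. Start at $-\infty$, and mark a new point each time $u$ has moved a distance $2^{-N}$ from its value at the previous mark. There are at most $2^{4N/3}$ new marks. Freezing $u$ between the marks gives a step function $u_N$ with $\sup\|u-u_N\|\le2^{-N}$. Put $u_{-1}=0$. Then $u_N-u_{N-1}$ has at most $C2^{4N/3}$ steps, with values of norm at most $3\cdot2^{-N}$. So it has $\ell\le C2^{-N/3}$. Since $u=\sum_N(u_N-u_{N-1})$ uniformly, the lemma follows by summing over $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bil}]
By Lemma \ref{lem:trans} and H\"older's inequality, \eqref{eq:Tdef} converges absolutely and defines a continuous function $T^a_{\alpha\beta}u$ on $[-\infty,\infty]$, which vanishes at $a$. By the duality between $\ell^{4/3}$ and $\ell^4$,
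\[
\|T^a_{\alpha\beta}u\|_{\cV_\alpha}\le2\sup_\psi\Big|\int q\,v[u]\,\overline\psi\Big| ,
\]
where $\psi$ runs over the broken waves in $\cH_\alpha$.

Consider the Fourier support of $v[u]\overline\psi$ in $(m,\xi)$. The piece $P_\gamma q$, with $\gamma=(l,\nu')$, contributes to the integral only if $|\nu'-\nu+\mu|_\infty\le1$ and
\[
|l-j|\le1\quad\text{when }j\ge k+2,\qquad\quad l\le k+2\quad\text{when }j\le k+1 .
\]
Let $\Gamma_{\alpha\beta}$ be the set of these $\gamma$. By Lemma \ref{lem:trans} we may take
\[
K_{\alpha\beta}=C\kappa_{jk}\sum_{\gamma\in\Gamma_{\alpha\beta}}\|P_\gamma q\|_{L^p(\R;\cH)} .
\]
We claim that, for $\gamma\in\Gamma_{\alpha\beta}$,
\begin{equation}\label{eq:wt}
\frac{\rho_\alpha}{\rho_\beta}\,\kappa_{jk}\le C\min(1,2^{(j-k)/2})\,\rho_\gamma .
\end{equation}
This is immediate for $n\ge3$, so let $n=2$. If $j\ge k+2$, then $\kappa_{jk}=2^{-k/4}\le\rho_\beta$ and $\rho_\alpha\le C\rho_\gamma$. If $j\le k+1$, then $\rho_\alpha/\rho_\beta\le C2^{(k-j)/4}$. So the left side is at most $C2^{(j-k)/2}2^{-k/4}$, and $2^{-k/4}\le C\rho_\gamma$. This proves \eqref{eq:wt}.

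Now fix $\beta$ and $\gamma$, and consider the $\alpha$ with $\gamma\in\Gamma_{\alpha\beta}$. They have boundedly many values of $\nu$, and at most three values of $j$ with $j\ge k+2$. So the sum of $\min(1,2^{(j-k)/2})$ over these $\alpha$ is at most $C$. Together with \eqref{eq:wt}, this gives \eqref{eq:K}.

It remains to prove \eqref{eq:loc}. For $n=2$ it follows from the last part of Lemma \ref{lem:trans}. For $n\ge3$ and $k\ge0$ it follows from $\|v[u](s)\|\le\|u(s)\|$. For $n\ge3$ and $k<0$, fix a unit vector $g\in\cH_{(0,0)}$ with $\widehat g\in C_c^\infty$ and $g(0)\ne0$. Then $|Eg|\ge c$ on a fixed ball in $\R^{n+1}$, and every space-time translate of $Eg$ is a broken wave in $\cH_{(0,0)}$. Cover $Q$ by boundedly many translates of the ball and apply Lemma \ref{lem:trans}.
\end{proof}

\section{The forward problems}\label{sec:fwd}

\subsection{Proof of Proposition \ref{prop:G}}

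Let $\cV$ be the Banach space of sums $u=\sum u_\beta$ with $\|u\|_{\cV}=\sum\rho_\beta\|u_\beta\|_{\cV_\beta}<\infty$. Its elements are continuous maps $[-\infty,\infty]\to Y$, and it contains $Y$ isometrically as the constant maps. By \eqref{eq:K}, the matrix $(T^a_{\alpha\beta})$ defines an operator $T_q^a$ on $\cV$. It is linear in $q$ and has norm at most $C_0\|q\|_X$.

By \eqref{eq:loc}, the series $v[u]=\sum v[u_\beta]$ converges in $L^{p'}_sL^2_{r,y}$ on unit cubes, uniformly over all cubes. So $|v[u]|^2$ and $q\,v[u]$ are uniformly locally integrable, and $\pa_rv[u]=Eu$. Each $v[u_\beta]$ lies in $L^\infty(\R;\cH)$, so its translates in $r$ tend to zero locally. The same then holds for $v[u]$.

If $q\in C_c^\infty$, then $q\,v[u]$ is a compactly supported $L^2$ function, and \eqref{eq:Tdef} says that
\begin{equation}\label{eq:Tsmooth}
(T^a_qu)(b)=\int_a^bE(-s)\big(q\,v[u]\big)(s)\,ds .
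\end{equation}
Applying $P_\alpha$, differentiating, and summing over $\alpha$, we obtain
\begin{equation}\label{eq:box}
\Box\,v[T_q^au]=q\,v[u].
\end{equation}
As distributions, both sides depend continuously on $q\in X$. So \eqref{eq:box} holds for all $q\in X$.

\medskip
\noindent\underline{Construction of $G_q$.}

Call $u\in\cV$ a solution for $q$ if $u(b)-u(a)=-(T_q^au)(b)$ for all $a,b$. The right side is additive in the interval, so it is enough to check this for one value of $a$. It involves only the values of $q$ and $u$ between $a$ and $b$.

If $C_0\|q\|_X<1$, there is exactly one solution with $u(a)=f$, namely
\begin{equation}\label{eq:neu}
u=\sum_{N\ge0}(-T_q^a)^Nf .
\end{equation}
For general $q$, use \eqref{eq:div} to cut $\R$ into intervals $I_1,\dots,I_J$, ordered from left to right, so that the pieces $q_i=1_{I_i}q$ satisfy $C_0\|q_i\|_X\le1/4$ and $J\le1+C\|q\|_X^2$. Joining solutions for the $q_i$ gives a solution for $q$. Conversely, a solution for $q$, restricted to $I_i$ and extended by constants, is a solution for $q_i$. So there is again exactly one solution with $u(a)=f$, and we define $G_q(b,a)f=u(b)$.

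Part (a) follows from uniqueness. Part (b), with $v=v[u]$, follows from \eqref{eq:box}, because $\Box v[f]=0$ for a constant $f$.

\medskip
\noindent\underline{Proof of (d).}

Evaluate the $N$-th term of \eqref{eq:neu} at $b$. As an operator on $f$, its $(\alpha,\beta)$ block has norm at most the entry $(K^N)_{\alpha\beta}$ of the $N$-th power of the matrix $K$, uniformly in $a$ and $b$. By \eqref{eq:K}, this term is a homogeneous polynomial in $q$ whose $\tn{\cdot}$ norm is at most $(C_0\|q\|_X)^N$. So $G_q$ is holomorphic for $C_0\|q\|_X<1$, and $\tn{G_q}\le2$ for $C_0\|q\|_X\le1/2$.

In general,
\[
G_q(b,a)=G_{q_J}(b,a)\cdots G_{q_1}(b,a)\qquad\text{for }a\le b,
\]
and the order is reversed for $a>b$. Hence $\tn{G_q}\le2^{J+1}$. The same intervals serve for all potentials near $q$, so $G_q$ is holomorphic on $X$. This proves (d). Continuity in $a,b$ follows as well, because $G_q(b,a)=G_{1_{(a,b)}q}(\infty,-\infty)$ for $a\le b$, and similarly for $a\ge b$.

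\medskip
\noindent\underline{Proof of (c).}

By (a), (d) and density, we may assume that $q\in C_c^\infty$ and $C_0\|q\|_X<1$. For $s\le0$, the multiplier $e^{is|\xi|^2/m}$ is bounded and holomorphic in $\operatorname{Im}m>0$. By the Paley--Wiener theorem, $E(s)$ then preserves the property of vanishing for $r>0$.

Let $u^{(N)}$ be the $N$-th term of \eqref{eq:neu}, and let $\Omega=\{s<a,\ r>0\}$. The function $E(s)u^{(0)}=E(s-a)\phi(a)$ vanishes on $\Omega$. Suppose $Eu^{(N)}$ vanishes on $\Omega$. Then $v[u^{(N)}]$ is independent of $r$ there, and its translates tend to zero, so it vanishes on $\Omega$. By \eqref{eq:Tsmooth},
\[
E(s)u^{(N+1)}(s)=\int_s^aE(s-s')\big(q\,v[u^{(N)}]\big)(s')\,ds' ,
\]
which also vanishes on $\Omega$. Summing over $N$ proves (c). \qed

\subsection{Proof of Proposition \ref{prop:V}}

Let $\Box^{-1}$ denote the retarded inverse of $\Box$. We first show that, for compactly supported $F\in L^2(\R^{n+1})$,
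\begin{equation}\label{eq:ret}
\pa_r\Box^{-1}F=\int_{-\infty}^sE(s-s')F(s')\,ds' .
\end{equation}
For $\ep>0$, the weight $e^{-s-\ep r}$ decays exponentially on the support of $\Box^{-1}F$. So we may take Fourier transforms, and $e^{-s-\ep r}\pa_r\Box^{-1}F$ is obtained from $e^{-s-\ep r}F$ by the multiplier
\[
\Big(1+i\sigma+\frac{|\xi|^2}{\ep+im}\Big)^{-1}.
\]
Its modulus is at most $1$. As $\ep\to0$ it tends almost everywhere to $(1+i\sigma-i|\xi|^2/m)^{-1}$, which is the multiplier of convolution with $1_{s>0}e^{-s}E(s)$. This proves \eqref{eq:ret}. By mollifying in $s$, it also holds for $F=\delta(s-\tau)f$ with compactly supported $f\in\cH$.

Now put
\[
w_\tau=1_{s>\tau}v_\tau,\qquad F_\tau=q\,\big(\delta(s-\tau)+w_\tau\big).
\]
By \eqref{eq:Tsmooth}, the function $\phi=\pa_rv_\tau$ satisfies
\begin{equation}\label{eq:duh}
\phi(s)=-E(s-\tau)q(\tau)-\int_\tau^sE(s-s')(qv_\tau)(s')\,ds' .
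\end{equation}
Comparing with \eqref{eq:ret}, we see that $w_\tau+\Box^{-1}F_\tau$ is independent of $r$. Its translates tend to zero as $R\to-\infty$, by Proposition \ref{prop:G}(b) and because $\Box^{-1}F_\tau=0$ for $r\ll0$. Hence $w_\tau=-\Box^{-1}F_\tau$. So $\delta(s-\tau)+w_\tau$ solves \eqref{eq:V}, and it equals $V_\tau$ by uniqueness. In particular $F_\tau=qV_\tau$.

Let $d=G_q(\infty,\cdot)\star q$. From the definition of $G_q$ and from \eqref{eq:duh},
\[
d(\tau)=-\lim_{s\to\infty}E(\tau-s)\phi(s)=E(\tau)\int_\R E(-s)F_\tau(s)\,ds .
\]
The Fourier transform of $d(\tau)$ in $(r,y)$ is therefore $e^{i\tau|\xi|^2/m}\,\widehat{qV_\tau}(\zeta)$, and it vanishes for large $|\tau|$. Taking the Fourier transform in $\tau$ at $\sigma=|\xi|^2/m-\lambda$ gives
\[
\widehat d\big(\zeta-(\lambda,0,0)\big)=\int e^{i\lambda\tau}\,\widehat{qV_\tau}(\zeta)\,d\tau=A(\zeta,\lambda).
\]
By \eqref{eq:Fdef}, $d=\F(q)$. \qed

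\end{document}
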